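\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\p}{\partial}
\newcommand{\ddt}{\frac{d}{dt}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ja}[1]{\llbracket #1\rrbracket}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\begin{document}
\title[Dynamic Griffith fracture]{Well-posedness of dynamic crack
propagation with Griffith's criterion along a prescribed path}
\author{Claude}
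\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove short-time existence and uniqueness for two-dimensional linear
elastodynamics coupled with Griffith's criterion for the motion of a crack
tip. The crack follows a given curve, the body may be heterogeneous and
anisotropic, and all speeds below the Rayleigh speed are admitted. If the
toughness increases strictly with the speed, the result covers initiation
and arrest. For running cracks it also covers the classical
rate-independent criterion. The proofs rest on regularity in time in a frame
attached to the tip, where the terms coupling the tip to the body cancel.
In the rate-independent case the missing dissipation is replaced by a
correction of the energy on all dyadic scales around the tip.
\end{abstract}

\maketitle

\section{Introduction}

We consider a crack that grows along a given curve $\Gamma$ in a linearly
elastic body $\Omega\subset\R^2$, with inertia taken into account. The model
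goes back to Griffith and Mott, and we refer to \cite{Freund} for its
mechanical background. Let $\Gamma$ be parametrized by arc length and let
$\Gamma_s$ be the part of $\Gamma$ with parameter at most $s$. The unknowns
are the displacement $u$ and the position $s(t)$ of the tip. The
displacement satisfies
\begin{equation}\label{wave}
\begin{aligned}
\rho\,\p_t^2u&=\operatorname{div}(\C\nabla u)
 &&\text{in }\Omega\setminus\Gamma_{s(t)},\\
(\C\nabla u)n&=0&&\text{on both faces of }\Gamma_{s(t)},\\
u=0\ \text{ on }\p_D\Omega,\qquad (\C\nabla u)n&=f
 &&\text{on }\p\Omega\setminus\p_D\Omega ,
\end{aligned}
\end{equation}
and the tip moves according to Griffith's criterion
\begin{equation}\label{griffith}
\dot s\ge0,\qquad G\le\kappa(s,\dot s),\qquad
\dot s\,\bigl(G-\kappa(s,\dot s)\bigr)=0 .
\end{equation}
Here $G$ is the dynamic energy release rate and $\kappa$ is the toughness.
In the classical theory $\kappa$ does not depend on $\dot s$.

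Most mathematical results concern \eqref{wave} for a \emph{given} function
$s$. Dal Maso and Larsen \cite{DL} constructed weak solutions for arbitrary
growing cracks. Uniqueness for smooth subsonic motions is shown in
\cite{NS,DLu,Caponi}, and the energy release rate of such motions is
computed in \cite{NS,CLT}. Much less is known about the coupled problem. For
a straight crack in a homogeneous isotropic medium the stress intensity
factor can be found explicitly \cite{Eshelby,Kostrov,Freund}, and Friedman
and Liu \cite{FL} studied the free boundary problem for straight cracks by
means of representation formulas. For curved cracks Dal Maso, Larsen and
Toader \cite{DLT1,DLT2} obtained global evolutions that satisfy the energy
balance and a weak maximal dissipation condition, within a class of motions
subject to a priori regularity bounds. This yields neither \eqref{griffith}
nor uniqueness. For the one-dimensional peeling test both are known
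\cite{DLN}. To our knowledge, existence and uniqueness for
\eqref{wave}--\eqref{griffith} with a curved path or a heterogeneous body
have been open, even for short times.

In this paper we solve the short-time problem. The obstacle to the usual
theory of free boundary problems is that $u$ behaves like $r^{1/2}$ at the
tip, so that $u\notin H^2$ and $\p_tu\notin H^1$. We follow an idea which
Abels, Dolzmann and Liu \cite{ADL} used for the Beris--Edwards model of
liquid crystals. If the coupling terms of a system cancel in the energy
estimate, the cancellation survives differentiation in time, and one time
derivative may control the nonlinear terms although no additional spatial
regularity is available. (For time derivatives in hyperbolic problems on
smooth domains see also \cite{DH}.) We show that
\eqref{wave}--\eqref{griffith} has this structure in a frame attached to the
tip. One time derivative then suffices if $\kappa$ increases strictly with
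the speed. In the classical case the tip has neither mass nor viscosity, and
the energy estimate gives no bound for variations of its speed. The main new
ingredient, Proposition~\ref{prop:normal}, recovers these variations from
the displacement on each dyadic annulus around the tip and removes the
critical term from the energy identity.

To state the results we fix our assumptions. The domain $\Omega$ is bounded
and Lipschitz. The curve $\Gamma$ is smooth and simple, meets $\p\Omega$
exactly at its endpoints, and divides $\Omega$ into two Lipschitz domains
$\Omega^\pm$. The initial tip $x_0\in\Omega$ has parameter $0$. The density
$\rho>0$ and the tensor $\C$ are smooth on $\overline\Omega$, and units are
chosen such that $\rho(x_0)=1$. Either $u$ is $\R^2$-valued and $\C$ has the
usual symmetries and is positive definite on symmetric matrices, or $u$ is
scalar and $\C$ is a positive definite symmetric matrix (antiplane shear).
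Finally,
\[
f\in C^3([0,\infty);L^2(\p\Omega)),\qquad \kappa\in C^\infty(\R^2),\qquad
\kappa(s,c)>0,\quad\p_c\kappa(s,c)\ge0\quad\text{for }c\ge0 .
\]
Let $\tau$ be the unit tangent at $x_0$. We denote by $c_R>0$ the supremum
of all $c\ge0$ for which there is $\alpha>0$ with
\begin{equation}\label{rayleigh}
\int_\Pi\C(x_0)\nabla\varphi:\nabla\varphi-c^2|\p_\tau\varphi|^2\,dx
\ge\alpha\int_\Pi|\nabla\varphi|^2\,dx\qquad\text{for all }\varphi\in H^1(\Pi)
\end{equation}
on both half-planes $\Pi$ bounded by the tangent line. For isotropic
materials this is the Rayleigh speed, or the shear wave speed in the
antiplane case. We fix any $c_*\in(0,c_R)$.

Let $H=L^2(\Omega,\rho\,dx)$, with inner product $(\cdot,\cdot)$ and norm
$\|\cdot\|$, and set
\[
V=\{v\in H^1(\Omega\setminus\Gamma_0):v=0\text{ on }\p_D\Omega\},\qquad
X=V\times H .
\]
In Lemma~\ref{lem:frame} we construct a vector field $b$, supported near
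$x_0$, whose flow $\Phi_s$ preserves $\rho\,dx$ and maps $\Gamma_0$ to
$\Gamma_s$ for $|s|\le s_*$. We put $D=b\cdot\nabla$ and use the unknowns
\[
c=\dot s,\qquad U=(v,p)=(u\circ\Phi_s,\ \p_tu\circ\Phi_s)\in X .
\]
Let $a$ be the elastic form $a(u,\varphi)=\int\C\nabla u:\nabla\varphi\,dx$.
For $U=(v,p)$ and $Z=(\varphi,\pi)$ in $X$ we define
\begin{gather*}
a_s(v,\varphi)=a(v\circ\Phi_{-s},\varphi\circ\Phi_{-s}),\qquad
\omega(U,Z)=(p,\varphi)-(\pi,v),\\
\cP(U,Z)=(p,D\varphi)+(\pi,Dv),\qquad
\cB_{s,c}(U,Z)=(p,\pi)+a_s(v,\varphi)+c\,\cP(U,Z).
\end{gather*}
Primes denote derivatives of $a_s$ with respect to $s$. As we check in
Section~\ref{sec:frame}, the weak form of \eqref{wave} and the energy release
rate are
\begin{gather}
\omega(\dot U,Z)+\cB_{s,c}(U,Z)=\langle f,\varphi\rangle
:=\int_{\p\Omega}f\cdot\varphi\qquad\text{for all }Z=(\varphi,\pi)\in X,
\label{eq}\\
G=\cP(U,\dot U)-\tfrac12a_s'(v,v).\label{G}
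\end{gather}

\begin{definition}\label{def}
A pair $U\in W^{1,\infty}(0,T;X)$, $s\in W^{1,\infty}(0,T)$ with $s\le s_*$
is a solution with initial value $U_0\in X$ if $U(0)=U_0$, $s(0)=0$, and
\eqref{eq} and \eqref{griffith} hold for almost every $t$, with $G$ given by
\eqref{G}.
\end{definition}

The initial data have to be compatible with the equations. We write
$U_j=(v_j,p_j)$ and let $\cZ_1$ be the set of all $U_0\in X$ for which there
are $c_0\in[0,c_*)$ and $U_1\in X$ such that \eqref{eq} and \eqref{griffith}
hold at $t=0$ with $(U,\dot U,s,c)=(U_0,U_1,0,c_0)$. For example, a body at
rest in equilibrium with $G\le\kappa(0,0)$ belongs to $\cZ_1$.

\begin{theorem}[Rate-dependent toughness]\label{thm1}
Assume that $\p_c\kappa>0$ for $c\ge0$, and let $U_0\in\cZ_1$. Then there
are $T>0$ and a unique solution $(U,s)$ on $[0,T]$ with initial value $U_0$.
It satisfies $s\in H^2(0,T)$ and $\dot s\le c_*$. If $(\tilde U,\tilde s)$ is
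any solution on $[0,T]$, then
\begin{equation}\label{stab}
\sup_{[0,T]}\bigl(\|\tilde U-U\|_X+|\tilde s-s|\bigr)\le C\|\tilde U(0)-U_0\|_X,
\end{equation}
where $C$ depends on $(\tilde U,\tilde s)$ only through its
$W^{1,\infty}$-norm.
\end{theorem}

Our second result includes the classical criterion and requires one more
compatibility condition. Let $\cZ_2$ be the set of all $U_0\in\cZ_1$ with
$c_0>0$ for which there are $c_1\in\R$ and $U_2\in X$ such that the time
derivatives of \eqref{eq} and of $G=\kappa(s,c)$ hold at $t=0$. This means
that, for all $Z\in X$,
\begin{gather*}
\omega(U_2,Z)+\cB_{0,c_0}(U_1,Z)+c_1\cP(U_0,Z)+c_0a_0'(v_0,\varphi)
=\langle\dot f(0),\varphi\rangle,\\
\cP(U_0,U_2)+\cP(U_1,U_1)-a_0'(v_0,v_1)-\tfrac{c_0}2a_0''(v_0,v_0)
=(c_0\p_s\kappa+c_1\p_c\kappa)(0,c_0).
\end{gather*}
Such data are constructed in Remark~\ref{rem:data}.

\begin{theorem}[Griffith's criterion for running cracks]\label{thm2}
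Let $U_0\in\cZ_2$. Then there are $T>0$ and a solution $(U,s)$ on $[0,T]$
with initial value $U_0$ such that
\[
U\in W^{2,\infty}(0,T;X),\qquad s\in W^{2,\infty}(0,T),\qquad
0<\dot s<c_*,\qquad G=\kappa(s,\dot s).
\]
It is unique among all solutions in the sense of Definition~\ref{def}, and
\eqref{stab} holds.
\end{theorem}

\begin{remark}
Theorem~\ref{thm2} applies in particular if $\kappa$ is constant. Both
theorems are local in time, the path is prescribed, and contact of the crack
faces is not taken into account. For rate-independent toughness we do not
treat initiation or arrest.
\end{remark}

\section{Preliminaries}

\subsection{Notation}
A dot denotes the time derivative. We abbreviate $\cB=\cB_{s(t),c(t)}$, so
that $\dot\cB=\dot c\,\cP+c\,a_s'$. The forms $\cB$ and $\cP$ are symmetric
and $\omega$ is antisymmetric. A form or functional on $V$ acts on $X$
through the first component. The components of $W\in X$ are always called
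$(w,q)$, and we set
\[
a_{s,c}(v,\varphi)=a_s(v,\varphi)-c^2(Dv,D\varphi).
\]

Near $x_0$ we use coordinates $y=(y_1,y_2)$. Here $y_1$ is the parameter of
the nearest point of $\Gamma$, and $y_2$ is the signed distance from
$\Gamma$, reparametrized on each normal line such that $\rho\,dx=dy$. The
differential of this change of variables at $x_0$ is orthogonal. The
\emph{slit} discs and annuli are
\[
B_r=\{|y|<r\}\setminus\{y_1\le0,\ y_2=0\},\qquad
A_r=B_{2r}\setminus\overline{B_{r/2}} .
\]
By $H^1_\circ(B_r)$ we denote the functions in $H^1(B_r)$ that vanish on the
circle $|y|=r$. They may jump across the slit. In these coordinates the
integrand of $a_{s,c}$ is $\A\nabla v:\nabla\varphi$, where $\A=\A(y;s,c)$ is
smooth. We call a constant tensor \emph{coercive} if its quadratic form
dominates a positive multiple of the Dirichlet integral on $H^1$ of each
half-plane $\{\pm y_2>0\}$.

\subsection{The moving frame}\label{sec:frame}
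Changes of variables that fix the tip are standard \cite{DD,NS,DLu}. We use
the flow of a solenoidal field, because then only the elastic form depends
on $s$.

\begin{lemma}\label{lem:frame}
There are a smooth vector field $b$, supported near $x_0$, and positive
constants $s_*,R_0,\alpha,K$ such that the following holds for $|s|\le s_*$
and $|c|\le c_*$. The flow $\Phi_s$ of $b$ preserves $\rho\,dx$ and
$\Omega^\pm$, and $\Phi_s(\Gamma_0)=\Gamma_s$. We have $D=\p_{y_1}$ on
$B_{R_0}$, and $(Dv,\varphi)=-(v,D\varphi)$ for $v,\varphi\in V$. The tensors
$\A(0;s,c)$ are uniformly coercive, and
\begin{equation}\label{garding}
a_{s,c}(w,w)+K\|w\|^2\ge\alpha\|w\|_V^2,\qquad
\cB_{s,c}(W,W)+K\|w\|^2\ge\alpha\|W\|_X^2 .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\theta,\phi\in C_c^\infty(-1,1)$ with $0\le\theta\le1$ and
$|\phi'|\le1$, such that $\theta=1$ and $\phi(z)=z$ near $0$. For small
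$\ell>0$ let
\[
b=(\p_2\Psi,-\p_1\Psi),\qquad\Psi(y)=\ell^2\theta(y_1/\ell)\,\phi(y_2/\ell^2).
\]
Then $b$ is solenoidal in $y$, tangent to $\Gamma$, and equal to $(1,0)$ near
the origin. This gives the assertions on $\Phi_s$ and $D$. Moreover,
$|b_1|\le1$ and $|b_2|\le C\ell$.

Let $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ on the support of $b$ and
$\chi_1=0$ for $|y|\ge4\ell$. On the support of $\chi_1$ the coefficients of
$a_0$ differ from their values at $x_0$ by $O(\ell)$, and
$|Dw|^2\le|\p_1w|^2+C\ell|\nabla w|^2$. On each of $\Omega^\pm$ we apply
\eqref{rayleigh} to $\chi_1w$ and Korn's inequality to $\chi_2w$. Terms
containing $\nabla\chi_i$ are of lower order. For small $\ell$ we obtain the
first inequality in \eqref{garding} at $s=0$, and then for small $|s|$ by
continuity. The coercivity of $\A(0;s,c)$ also follows from \eqref{rayleigh}
by continuity. Finally, $\cB_{s,c}(W,W)=\|q+cDw\|^2+a_{s,c}(w,w)$.
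\end{proof}

If $u=v\circ\Phi_{-s}$, then $\p_tu=(\dot v-cDv)\circ\Phi_{-s}$. Writing the
test functions in the weak formulation of \eqref{wave} in the same way, we
obtain
\begin{equation}\label{components}
p=\dot v-cDv,\qquad
(\dot p,\varphi)+c(p,D\varphi)+a_s(v,\varphi)=\langle f,\varphi\rangle
\quad\text{for all }\varphi\in V .
\end{equation}
This is \eqref{eq}. Since $D$ is skew, the second equation and \eqref{G} can
be written as
\begin{equation}\label{elliptic}
a_{s,c}(v,\varphi)=(h,\varphi)+\langle f,\varphi\rangle,\qquad
G=-(h,Dv)-\tfrac12a_s'(v,v),\qquad h:=cD\dot v-\dot p .
\end{equation}
The choice $Z=\dot U$ in \eqref{eq} gives
\[
\ddt\Bigl(\tfrac12\|\p_tu\|^2+\tfrac12a(u,u)\Bigr)+\dot s\,G
=\langle f,\dot v\rangle .
\]
Thus $G$ is the energy released per unit length, and every solution satisfies
Griffith's energy balance. The next lemma identifies $G$, also for
$\dot s=0$, with the usual dynamic $J$-integral. In particular, its value
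does not depend on the choice of $b$.

\begin{lemma}\label{lem:J}
Suppose that \eqref{elliptic} holds at some time with $|s|\le s_*$,
$|c|\le c_*$ and $h\in H$. Let $\chi_r=\chi(y/r)$, where $\chi$ is smooth,
$\chi=1$ for $|y|\le1/2$, $\chi=0$ for $|y|\ge2$, and $2r\le R_0$. Then
\[
G=\int_{A_r}\A\nabla v:(\p_1v\otimes\nabla\chi_r)
-\tfrac12(\A\nabla v:\nabla v)\,\p_1\chi_r\,dy
+O\bigl(\|h\|\,\|\nabla v\|_{L^2(B_{2r})}+\|\nabla v\|_{L^2(B_{2r})}^2\bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{garding} and elliptic regularity, $v$ is of class $H^2$ near the
support of $b$, up to the crack faces but away from the tip. Hence
$(1-\chi_r)Dv\in V$. Let $e_s[v]$ be the integrand of $a_s(v,v)$ with respect
to $dy$. We differentiate the identity
$e_{s+\lambda}[v]=e_s[v\circ\Phi_{-\lambda}]\circ\Phi_\lambda$ at $\lambda=0$
and use $2Dv\cdot D^2v=D|Dv|^2$. This gives
\[
2\A\nabla v:\nabla Dv=D(\A\nabla v:\nabla v)-e_s'[v].
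\]
Now test \eqref{elliptic} with $(1-\chi_r)Dv$ and integrate by parts, using
that $b$ is tangent to $\Gamma$. The formula follows, with the remainder
$-(h,\chi_rDv)-\frac12\int\chi_re_s'[v]\,dy$.
\end{proof}

\subsection{A cancellation property}
All our energy estimates are instances of the following identity. In it the
variation $\gamma$ of the speed is multiplied by $\cP(U,\dot W)$, which is
the leading part of the variation of $G$.

\begin{lemma}\label{lem:cancel}
Let $\hat X$ be a closed subspace of $X$, and let $W\in W^{1,\infty}(0,T;\hat X)$,
$F\in W^{1,1}(0,T;X')$ and $c\in W^{1,1}(0,T)$. Suppose that
\begin{equation}\label{lin}
\omega(\dot W,Z)+\cB(W,Z)+\gamma\,\cP(U,Z)=\langle F,Z\rangle
\qquad\text{for all }Z\in\hat X
\end{equation}
with some functions $\gamma$ and $U$ with values in $\R$ and $X$. Then
\begin{equation}\label{cancel}
\ddt\Bigl(\tfrac12\cB(W,W)-\langle F,W\rangle\Bigr)+\gamma\,\cP(U,\dot W)
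=\tfrac12\dot\cB(W,W)-\langle\dot F,W\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Choose $Z=\dot W$ and use $\omega(\dot W,\dot W)=0$.
\end{proof}

\subsection{Decay of the energy at the tip}
The following lemma is needed only for Theorem~\ref{thm2}. The exponent
$1/2$ and the absence of logarithms are known for general elliptic systems
\cite{DW,CD}. We include a proof because we need uniform constants. No
symmetry is assumed.

\begin{lemma}\label{lem:tip}
Let $\A$ be Lipschitz for $|y|\le R_0$, with $\A(0)$ coercive. Suppose that
$z\in H^1(B_{R_0};\R^m)$ and $h\in L^2(B_{R_0};\R^m)$ satisfy
$\int\A\nabla z:\nabla\varphi=\int h\cdot\varphi$ for all
$\varphi\in H^1_\circ(B_{R_0})$. Then
\[
\|\nabla z\|_{L^2(B_r)}\le Cr^{1/2}\bigl(\|\nabla z\|_{L^2(B_{R_0})}
+\|h\|_{L^2(B_{R_0})}\bigr)\qquad\text{for }r\le R_0 .
\]
The constant depends only on $m$, $R_0$, the Lipschitz norm of $\A$ and the
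coercivity constant.
\end{lemma}

\begin{proof}
\textit{Step 1: Constant coefficients and $h=0$.} By scaling let $R_0=1$ and
$\|\nabla z\|_{L^2(B_1)}=1$, and let $z$ have mean zero. For
$g\in H^{1/2}(\R)$ let $E_\A g$ be the function with finite Dirichlet
integral on both half-planes that has the jump $g$ across $\{y_2=0\}$ and
satisfies $\int\A\nabla E_\A g:\nabla\varphi=0$ for all $\varphi$ without
jump. By the Lax--Milgram lemma it exists and is unique up to a constant. The
form
\[
\mathfrak b_\A(g,g')=\int\A\nabla E_\A g:\nabla\varphi,
\qquad\text{where $\varphi$ has the jump }g',
\]
is bounded and coercive on $\dot H^{1/2}(\R)$. It is invariant under
translations and dilations. It is also invariant under $g\mapsto g(-\,\cdot)$,
because the system is invariant under $y\mapsto-y$. Hence its Fourier symbol
is $|\xi|$ times a constant real matrix. Comparing with the Dirichlet
integral, for which we write $\A=I$, we find
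$\mathfrak b_\A(g,g')=\mathfrak b_I(Qg,g')$ with a matrix $Q$ such that
$|Q|+|Q^{-1}|\le C$.

Let $\zeta$ be the product of $z$ with a cut-off function that equals $1$ for
$|y|\le1/2$, and let $g$ be its jump. Then $\zeta-E_\A g$ has no jump and
solves the homogeneous system in the full disc of radius $1/2$. It is
therefore smooth there, with uniform interior bounds. Let $\mathfrak t$ be
its conormal derivative on $\{y_2=0\}$. For $\varphi\in H^1_\circ(B_{1/4})$
with jump $g'$ the equation for $z$ gives
$\mathfrak b_\A(g,g')=\int\mathfrak t\cdot g'$, with the appropriate
orientation. Consequently
$\mathfrak b_I(g,g')=\int Q^{-1}\mathfrak t\cdot g'$.

Thus $E_Ig$ is harmonic in $B_{1/4}$ and has the smooth Neumann data
$Q^{-1}\mathfrak t$ on the slit. The classical estimate for this problem
gives $|\nabla E_Ig|\le C|y|^{-1/2}$ in $B_{1/8}$. The function
$d=\zeta-E_Ig$ has no jump, and in the full disc of radius $1/8$ it solves
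\[
\operatorname{div}(\A\nabla d)=-\operatorname{div}\mathbb F,\qquad
\mathbb F=\A\nabla E_Ig,\qquad\|\mathbb F\|_{L^2(B_r)}\le Cr^{1/2}.
\]
Campanato's interior estimate for systems with constant coefficients
\cite[Chapter~III]{Giaquinta} transfers this bound from $\mathbb F$ to
$\nabla d$. Hence $\|\nabla z\|_{L^2(B_r)}\le Cr^{1/2}$.

\step{Step 2: The general case.} Let the bracket in the assertion be equal
to $1$, and put $r_i=2^{-i}R_0$. Let $z_i\in z+H^1_\circ(B_{r_i})$ solve the
homogeneous problem in $B_{r_i}$ with the tensor $\A(0)$. Coercivity and
Poincar\'e's inequality give $\|\nabla(z-z_i)\|_{L^2(B_{r_i})}\le Cr_i$. We
apply Step 1 to $z_0$ and to the differences $z_{i+1}-z_i$, and obtain
\[
\|\nabla z\|_{L^2(B_{r_n})}\le Cr_n+C\sum_{i<n}(r_n/r_i)^{1/2}r_i+Cr_n^{1/2}
\le Cr_n^{1/2}.\qedhere
\]
\end{proof}

\section{One time derivative and proof of Theorem~\ref{thm1}}

We use a Galerkin method in which the tip is given a small mass and the
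constraint $\dot s\ge0$ is penalized. Let $V_n$ be increasing
finite-dimensional subspaces of $V$ with dense union that contain $v_0$ and
$v_1$. Set $X_n=V_n\times H$ and $\eps=1/n$. Let $G_0$ be the initial value
of $G$, and define
\[
\lambda=\kappa(0,c_0)-G_0\ge0,\qquad
\beta(c)=\eps^{-1}\min(c-\eps\lambda,0).
\]
Since $c_0\lambda=0$, we have $\beta(c_0)=-\lambda$. We seek $U(t)\in X_n$ and
$s(t)$ such that
\begin{equation}\label{gal}
\eqref{eq}\text{ holds for all }Z\in X_n,\qquad
G=\kappa(s,c)+\beta(c)+\eps\dot c ,
\end{equation}
with $(v,\dot v,s,c)=(v_0,v_1,0,c_0)$ at $t=0$. The first equation includes
$p=\dot v-cDv$. After eliminating $p$, \eqref{gal} is a second order system of
ordinary differential equations for $(v,s)$. Its mass matrix is given by the
positive definite form $\|\ddot v-\dot cDv\|^2+\eps\dot c^2$, and all other
terms are locally Lipschitz. Hence there is a local solution, and $\dot U$ and
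$\dot c$ are locally Lipschitz.

\begin{prop}[A priori bounds]\label{prop:apriori}
Under the assumptions of Theorem~\ref{thm1} there are $T,C>0$, independent of
$n$, such that the solution of \eqref{gal} exists on $[0,T]$ and satisfies
\[
|s|\le s_*,\qquad|c|\le c_*,\qquad
\|U\|_{W^{1,\infty}(0,T;X)}+\|\dot c\|_{L^2(0,T)}\le C .
\]
\end{prop}

\begin{proof}
\textit{Step 1: The initial time.} Comparing \eqref{gal} at $t=0$ with the
conditions defining $\cZ_1$, we find
\[
(\dot p(0)-p_1,\varphi)=0\quad\text{for }\varphi\in V_n,\qquad
(\dot p(0)-p_1,Dv_0)=\eps\dot c(0).
\]
Since $\dot p(0)+c_0Dv_1=\ddot v(0)-\dot c(0)Dv_0$, it follows that
\[
\bigl(\dot p(0)-p_1,\ \dot p(0)+c_0Dv_1\bigr)+\eps\dot c(0)^2=0 .
\]
Thus $\|\dot U(0)\|_X^2+\eps\dot c(0)^2\le C$.

\step{Step 2: The differentiated system.} Choose $\delta,\kappa_0>0$ such that
$|s|+|c-c_0|\le\delta$ implies $|s|\le s_*$, $|c|\le c_*$ and
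$\p_c\kappa\ge\kappa_0$. We argue as long as this condition holds and $t\le1$.
The function $W=\dot U$ satisfies \eqref{lin} on $X_n$ with $\gamma=\dot c$
and $F=\dot f-c\,a_s'(v,\cdot)$. Differentiation of \eqref{G} gives
\begin{equation}\label{dG}
\dot G=\cP(U,\ddot U)+\cP(\dot U,\dot U)-a_s'(v,\dot v)-\tfrac c2a_s''(v,v).
\end{equation}
Since $\beta$ is nondecreasing, \eqref{gal} gives
$\dot c\,\dot G\ge\frac\eps2\ddt\dot c^2+\kappa_0\dot c^2-C|\dot c|$. Put
\[
Y=\tfrac12\cB(\dot U,\dot U)-\langle F,\dot U\rangle+\tfrac K2\|\dot v\|^2
+\tfrac\eps2\dot c^2+C_1(1+\|U\|_X^2).
\]
For large $C_1$, \eqref{garding} shows that $Y$ is comparable to
$1+\|U\|_X^2+\|\dot U\|_X^2+\eps\dot c^2$. We insert \eqref{dG} into
\eqref{cancel}, and we use $\ddot v=\dot p+cD\dot v+\dot cDv$ to differentiate
$\|\dot v\|^2$. The result is
\[
\dot Y+\kappa_0\dot c^2\le C(1+|\dot c|)Y,\qquad\text{hence}\qquad
\dot Y+\tfrac12\kappa_0\dot c^2\le CY^2 .
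\]
By Step 1, $Y$ and $\int_0^t\dot c^2$ are bounded on a time interval
independent of $n$. As $|c-c_0|\le Ct^{1/2}$, we have $|s|+|c-c_0|<\delta$ on
a smaller such interval. The assertion follows by continuation.
\end{proof}

Although $G$ is quadratic in $\nabla v$, these bounds suffice to pass to the
limit.

\begin{prop}[Compactness]\label{prop:compact}
Let $V_n$ be increasing closed subspaces of $V$ with dense union. Suppose
that $U^n(t)\in V_n\times H$ and $s^n$ satisfy \eqref{eq} for
$Z\in V_n\times H$, with $|s^n|\le s_*$ and $|c^n|\le c_*$. Let $U^n$ be
bounded in $W^{1,\infty}(0,T;X)$ and $s^n$ in $H^2(0,T)$. Then a subsequence
converges weakly-$*$ in these spaces to a solution $(U,s)$ of \eqref{eq}, and
$G^n\to G$ weakly-$*$ in $L^\infty(0,T)$.
\end{prop}

\begin{proof}
For a subsequence, $s^n\to s$ in $C^1([0,T])$ and $v^n\to v$ in $C([0,T];H)$,
because $V$ embeds compactly into $H$. Hence we may pass to the limit in
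\eqref{eq}, and $h^n\to h$ weakly-$*$ in $L^\infty(0,T;H)$. Testing
\eqref{elliptic} with $v^n$ gives
\[
\int_0^Ta_{s^n,c^n}(v^n,v^n)\,dt\longrightarrow
\int_0^T(h,v)+\langle f,v\rangle\,dt=\int_0^Ta_{s,c}(v,v)\,dt .
\]
By \eqref{garding}, $v^n\to v$ strongly in $L^2(0,T;V)$. The convergence of
$G^n$ now follows from the formula for $G$ in \eqref{elliptic}.
\end{proof}

The next estimate is used for both theorems. Only one of the two solutions
has to be subsonic or to have an integrable acceleration.

\begin{prop}[Difference of two solutions]\label{prop:diff}
Let $(U,s)$ and $(\tilde U,\tilde s)$ be solutions on $[0,T]$, and assume that
$c\in W^{1,1}(0,T)$ and $c\le c_*$. Let $\kappa_0\ge0$ be the minimum of
$\p_c\kappa$ on $[0,s_*]\times[0,c_*+\|\tilde c\|_{L^\infty}]$. Set
\[
W=\tilde U-U,\qquad\sigma=\tilde s-s,\qquad\gamma=\dot\sigma,\qquad
\mathfrak d=\|W\|_X+|\sigma| .
\]
Then, for all $t\in[0,T]$,
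\begin{equation}\label{diff}
\mathfrak d(t)^2+\kappa_0\int_0^t\gamma^2
\le C\Bigl(\mathfrak d(0)^2+\sigma(t)^2+\int_0^t(1+|\dot c|)\,\mathfrak d^2
+\Bigl|\int_0^t\gamma\,\cP(\dot U,W)\Bigr|\Bigr).
\end{equation}
\end{prop}

\begin{proof}
Write $\ja{a}=a_{\tilde s}-a_s$ and $\ja{a'}=a'_{\tilde s}-a'_s$. The
difference satisfies
\begin{equation}\label{diffeq}
\omega(\dot W,Z)+\cB(W,Z)+\gamma\,\cP(\tilde U,Z)=-\ja{a}(\tilde v,\varphi).
\end{equation}
Since $\p_t\ja{a}=\gamma a'_{\tilde s}+c\ja{a'}$, Lemma~\ref{lem:cancel} gives
\[
\ddt\Bigl(\tfrac12\cB(W,W)+\ja{a}(\tilde v,w)\Bigr)+\gamma\,\cP(\tilde U,\dot W)
=\gamma\,a'_{\tilde s}(\tilde v,w)+O\bigl((1+|\dot c|)\mathfrak d^2\bigr).
\]
On the other hand, by \eqref{G},
\[
\cP(\tilde U,\dot W)=\tilde G-G-\cP(\dot U,W)+a'_{\tilde s}(\tilde v,w)
-\tfrac12a'_{\tilde s}(w,w)+\tfrac12\ja{a'}(v,v).
\]
The terms $\gamma\,a'_{\tilde s}(\tilde v,w)$ cancel, and
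$\gamma\,a'_{\tilde s}(w,w)=O(\mathfrak d^2)$ because $\gamma$ is bounded.
Criterion \eqref{griffith} for the two solutions implies
\[
\gamma(\tilde G-G)\ge\gamma\bigl(\kappa(\tilde s,\tilde c)-\kappa(s,c)\bigr)
\ge\kappa_0\gamma^2+\gamma\bigl(\kappa(\tilde s,c)-\kappa(s,c)\bigr).
\]
We write $\kappa(\tilde s,c)-\kappa(s,c)+\frac12\ja{a'}(v,v)=m\sigma$, where
\[
m=\int_0^1\p_s\kappa(s+\theta\sigma,c)+\tfrac12a''_{s+\theta\sigma}(v,v)\,d\theta,
\qquad|m|\le C,\qquad|\dot m|\le C(1+|\dot c|).
\]
Using $\gamma m\sigma=\frac12\ddt(m\sigma^2)-\frac12\dot m\sigma^2$, we arrive at
\[
\ddt\Bigl(\tfrac12\cB(W,W)+\ja{a}(\tilde v,w)+\tfrac12m\sigma^2\Bigr)
+\kappa_0\gamma^2\le\gamma\,\cP(\dot U,W)+C(1+|\dot c|)\mathfrak d^2 .
\]
Finally, $\ddt(w-\sigma Dv)=q+\tilde cDw-\sigma D\dot v$. Therefore
$\|w(t)\|\le\mathfrak d(0)\,C+C|\sigma(t)|+C\int_0^t\mathfrak d$. Integration
and \eqref{garding} yield \eqref{diff}.
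\end{proof}

\noindent\textit{Proof of Theorem~\ref{thm1}.}
By Propositions~\ref{prop:apriori} and~\ref{prop:compact}, a subsequence of the
solutions of \eqref{gal} converges to a solution of \eqref{eq} with
$U(0)=U_0$, $s(0)=0$, $s\in H^2(0,T)$ and $|c|\le c_*$. The penalty term
$\beta(c^n)=G^n-\kappa(s^n,c^n)-\eps\dot c^n$ converges weakly in $L^2(0,T)$ to
$G-\kappa(s,c)$. It is nonpositive, so $G\le\kappa(s,c)$. It is bounded in
$L^2(0,T)$, so $c\ge0$. On every compact set on which $c>0$ it vanishes for
large $n$, so $G=\kappa(s,c)$ there. This proves \eqref{griffith}.

In Proposition~\ref{prop:diff} we now have $\kappa_0>0$. Both
$\sigma(t)^2=2\int_0^t\sigma\gamma$ and the last term in \eqref{diff} are
bounded by $C\int_0^t|\gamma|\mathfrak d$. Young's and Gronwall's inequalities
give \eqref{stab}, and hence uniqueness.\qed

\section{Two time derivatives and proof of Theorem~\ref{thm2}}

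If $\p_c\kappa=0$, the term $\gamma\,\cP(\dot U,W)$ in \eqref{diff} can no
longer be absorbed. The same term occurs in the estimate for $\ddot U$. In
Section~\ref{sec:tip} we determine the size of a solution near the tip, and
in Section~\ref{sec:normal} we use it to write this term as a time derivative
plus a harmless remainder. In Section~\ref{sec:visc} we solve a problem with a
small viscosity at the tip, which is removed in Section~\ref{sec:final}.

\subsection{Estimates near the tip}\label{sec:tip}
We call a solution of \eqref{eq} on $[0,T]$ \emph{$M$-regular} if
\[
|s|\le s_*,\qquad|c|\le c_*,\qquad
\|U\|_{W^{2,\infty}(0,T;X)}+\|\dot c\|_{L^\infty(0,T)}\le M,\qquad G\ge1/M .
\]
In this subsection and the next, constants may depend on $M$ but not on $T$.

\begin{prop}\label{prop:tip}
There are $r_0,C>0$ such that every $M$-regular solution satisfies, for
$r\le r_0$ and almost all $t$,
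\begin{gather}
\bigl\||\nabla v|+|\nabla\dot v|+|p|+|\dot p|\bigr\|_{L^2(A_r)}\le Cr^{1/2},
\label{up1}\\
\bigl\||\nabla^2v|+|\nabla^2\dot v|+|\nabla p|+|\nabla\dot p|\bigr\|_{L^2(A_r)}
\le Cr^{-1/2},\label{up2}\\
\|Dv-m\|_{L^2(A_r)}\ge C^{-1}r^{1/2}\qquad\text{for all constants }m.\label{low}
\end{gather}
For each fixed $r$, the functions $Dv$, $D\dot v$, $p$ and $\dot p$ are bounded
in $H^1$ of the part of $\Omega\setminus\Gamma_0$ outside $B_r$.
\end{prop}

\begin{proof}
\textit{Step 1: Upper bounds.} The function $h$ in \eqref{elliptic} is bounded
in $W^{1,\infty}(0,T;H)$. We differentiate \eqref{elliptic} in time. For
$\theta>0$ the pair $z=(v,\theta\dot v)$ then solves, near the support of $b$,
a system with right-hand side $(h,\theta\dot h)$ and coefficient tensor
\[
\begin{pmatrix}\A&0\\ \theta\,\p_t\A&\A\end{pmatrix}.
\]
For small $\theta=\theta(M)$ this tensor is coercive at the tip, and its form
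satisfies G\aa rding's inequality. Lemma~\ref{lem:tip} gives
$\|\nabla z\|_{L^2(B_r)}\le Cr^{1/2}$. The local $H^2$-estimate, rescaled to
$A_r$, gives $\|\nabla^2z\|_{L^2(A_r)}\le Cr^{-1/2}$. Away from the tip it
bounds $Dz$ in $H^1$. The assertions on $p$ and $\dot p$ follow from
\[
p=\dot v-cDv,\qquad\dot p=\ddot v-\dot cDv-cD\dot v,
\]
because $V\subset L^4$ implies $\|\varphi\|_{L^2(B_r)}\le Cr^{1/2}\|\varphi\|_V$.

\step{Step 2: The lower bound.} If \eqref{low} fails, there are $M$-regular
solutions, times and radii $r_n\to0$ such that the rescaled displacements
$z_n(y)=r_n^{-1/2}v^n(t_n,r_ny)$ satisfy
$\inf_m\|\p_1z_n-m\|_{L^2(A_1)}\to0$. By Step 1 a subsequence converges, modulo
constants, strongly in $H^1$ on all slit annuli. The limit $z$ solves a
homogeneous strongly elliptic system with constant coefficients in the slit
plane, and $\|\nabla z\|_{L^2(A_R)}\le CR^{1/2}$ for all $R$.

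The function $z$ is real analytic and $\p_1z$ is constant on $A_1$. Hence
$\p_1z$ is constant everywhere, and the system gives $\p_2^2z=0$. Thus
$\nabla z$ is constant, and it vanishes by the growth bound. Now
Lemma~\ref{lem:J} gives
\[
1/M\le G^n(t_n)\le C\|\nabla z_n\|_{L^2(A_1)}^2+Cr_n^{1/2}\longrightarrow0,
\]
a contradiction.
\end{proof}

\subsection{A correction of the energy}\label{sec:normal}
The idea is as follows. Since $Dv$ is singular at the tip, the relation
$\dot w=q+cDw+\gamma Dv+\dots$ determines $\gamma$ on \emph{every} small
annulus, up to a time derivative. We split $\cP(\dot U,W)$ into the
contributions of these annuli and use on each of them its own representation
of $\gamma$. The integration by parts in time that follows is in the spirit of
the modified energy method, cf.~\cite{HITW}.

\begin{prop}\label{prop:normal}
Let $(U,s)$ be $M$-regular. Suppose that $W\in L^\infty(0,T;X)$,
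$\gamma\in L^1(0,T)$ and $R\in L^\infty(0,T;X')$ satisfy
\begin{equation}\label{weaklin}
\ddt\omega(W,Z)+\gamma\,\cP(U,Z)=\langle R,Z\rangle\qquad\text{for all }Z\in X
\end{equation}
in the sense of distributions. Put $e=\|W\|_X+\|R\|_{X'}$. Then for every
$\eta>0$ there are absolutely continuous functions $\mu$ and $\cN$ such that,
almost everywhere,
\begin{align}
|\mu|&\le\eta\|W\|_X,&|\gamma-\dot\mu|&\le C_\eta e,\label{nf1}\\
|\cN|&\le\eta\|W\|_X^2,&|\gamma\,\cP(\dot U,W)-\dot\cN|&\le C_\eta e^2.\label{nf2}
\end{align}
The constant $C_\eta$ depends only on $\eta$ and $M$.
\end{prop}

\begin{proof}
Fix $j_0$ with $2^{-j_0}\le r_0$. Let $O_j=A_{2^{-j}}$ for $j>j_0$ and
$O_{j_0}=\Omega\setminus\Gamma_0$. Choose a smooth partition of unity
$(\chi_j)_{j\ge j_0}$ on $\Omega\setminus\{x_0\}$ with $|\nabla\chi_j|\le C2^j$.
We require that $\chi_{j_0}$ vanishes near the tip and that $\chi_j$ is
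supported in $\{2^{-j-1}<|y|<2^{-j+1}\}$ for $j>j_0$. Set
$n_j=\|\nabla w\|_{L^2(O_j)}+\|q\|_{L^2(O_j)}$. Then
$\sum_jn_j^2\le C\|W\|_X^2$.

\step{Step 1: The speed at scale $2^{-j}$.} For $j>j_0$ let $m_j$ be the mean
of $Dv$ on $O_j$, and set
\[
\pi_j=\frac{\mathbf 1_{O_j}(Dv-m_j)}{\|Dv-m_j\|^2_{L^2(O_j)}},\qquad
Z_j=(0,\pi_j),\qquad\mu_j=(\pi_j,w)=-\omega(W,Z_j).
\]
Then $\cP(U,Z_j)=1$, and $\pi_j$ and $\dot\pi_j$ have mean zero. By
\eqref{up1} and \eqref{low}, $\|\pi_j\|+\|\dot\pi_j\|\le C2^{j/2}$. We use the
Lipschitz function $t\mapsto Z_j(t)$ as a test function in \eqref{weaklin} and
find
\[
\gamma=\dot\mu_j+g_j,\qquad g_j=\langle R,Z_j\rangle-(\dot\pi_j,w).
\]
Poincar\'e's inequality on $O_j$ gives
$|\mu_j|+|(\dot\pi_j,w)|\le C2^{-j/2}n_j$.

\step{Step 2: The critical term at scale $2^{-j}$.} For $j\ge j_0$ set
\[
T_j=\bigl(\chi_jD\dot v,\ D(\chi_j\dot p)\bigr),\qquad
P_j=\omega(W,T_j)=(q,\chi_jD\dot v)+(\chi_j\dot p,Dw).
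\]
Then $\sum_jP_j=\cP(\dot U,W)$. By Proposition~\ref{prop:tip} we have
$T_j\in X$, $\|T_j\|_X\le C2^{j/2}$ and $|P_j|\le C2^{-j/2}n_j$. Testing
\eqref{weaklin} with $T_j$ yields
\[
\dot P_j=-\gamma\ell_j+k_j,\qquad\ell_j=\cP(U,T_j),\qquad
k_j=\langle R,T_j\rangle+(q,\chi_jD\ddot v)+(\chi_j\ddot p,Dw).
\]
To justify this, mollify $\dot U$ in time in the definition of $T_j$ and pass
to the limit. The mollifications of $T_j$ and $\ddot U$ converge in $X$,
boundedly and almost everywhere. The last two terms in $k_j$ are bounded by
$Cn_j$.

By \eqref{up1} and the bound for $T_j$ we have $|\ell_j|\le C$. Since $D$ is
skew, $\ell_j(t)-\ell_j(t')$ equals
\[
\cP\bigl(U(t)-U(t'),T_j(t)\bigr)
-\bigl(Dp(t'),\chi_jD(\dot v(t)-\dot v(t'))\bigr)
-\bigl(\chi_j(\dot p(t)-\dot p(t')),D^2v(t')\bigr).
\]
Hence Proposition~\ref{prop:tip} shows that $\ell_j$ is Lipschitz, with
$|\dot\ell_j|\le C2^{j/2}$.

Now define
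\[
e_j=n_j+2^{-j/2}\bigl(|\langle R,Z_j\rangle|+|\langle R,T_j\rangle|\bigr),
\qquad Z_{j_0}:=0 .
\]
The elements $2^{-j/2}Z_j$ and $2^{-j/2}T_j$ are bounded in $X$, and their
supports have bounded overlap. Therefore $\sum_je_j^2\le Ce^2$. We have shown
that
\begin{equation}\label{sizes}
|\mu_j|+|P_j|\le C2^{-j/2}n_j,\qquad|g_j|+|k_j|\le C2^{j/2}e_j,\qquad
|\ell_j|+2^{-j/2}|\dot\ell_j|\le C .
\end{equation}

\step{Step 3: Summation.} For all $i>j_0$ and $j\ge j_0$, the formulas for
$\dot\mu_i$ and $\dot P_j$ imply
\begin{equation}\label{key}
\gamma P_j=\ddt\Bigl(\mu_iP_j+\tfrac12\ell_j\mu_i^2\Bigr)
+g_iP_j-\mu_ik_j+\mu_ig_i\ell_j-\tfrac12\mu_i^2\dot\ell_j .
\end{equation}
Fix $N>j_0$ and choose $i=i(j)=\max(j,N)$. Set
\[
\mu=\mu_N,\qquad
\cN=\sum_{j\ge j_0}\Bigl(\mu_{i(j)}P_j+\tfrac12\ell_j\mu_{i(j)}^2\Bigr).
\]
By \eqref{sizes}, the last four terms in \eqref{key} are bounded by $Ce_j^2$
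if $j\ge N$, and by $C_Ne^2$ for the finitely many $j<N$. Moreover,
\[
|\mu|\le C2^{-N/2}\|W\|_X,\qquad
|\cN|\le C\bigl(2^{-N/2}+(N-j_0+1)2^{-N}\bigr)\|W\|_X^2 .
\]
All series converge boundedly and $\gamma\in L^1(0,T)$, so we may sum
\eqref{key} over $j$. For large $N$ this proves \eqref{nf1} and \eqref{nf2}.
\end{proof}

\subsection{The problem with viscosity}\label{sec:visc}
Let $U_0\in\cZ_2$ and $0<\nu\le1$. We consider \eqref{eq} together with
\begin{equation}\label{visc}
G=\kappa(s,c)+\nu\,(c-c_0-c_1t).
\end{equation}
The data $(U_0,U_1,U_2,c_0,c_1)$ satisfy this system and its time derivative
at $t=0$, for every $\nu$. The Galerkin approximation of the system is
\begin{equation}\label{gal2}
\eqref{eq}\text{ holds for all }Z\in X_n,\qquad
G=\kappa(s,c)+\nu\,(c-c_0-c_1t)+\eps\,(\dot c-\dot c(t_0)),
\end{equation}
where $t_0$ is the initial time and $\dot c(t_0)$ is prescribed.

\begin{lemma}\label{lem:second}
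Let $(U,s)$ be either a solution of \eqref{gal2}, or a solution of \eqref{eq}
and \eqref{visc} with $U\in W^{2,\infty}(X)$ and $c\in H^2$. In the second case
put $\eps=0$. Assume that $t\le2$, $|s|\le s_*$, $0\le c\le c_*$ and
$\|U\|_X+\|\dot U\|_X+|\dot c|\le L$. Set $W=\ddot U$ and $\gamma=\ddot c$. Then
there are a constant $C_L$, depending only on $L$, and a function $\cE$,
locally absolutely continuous, such that almost everywhere
\begin{gather}
C_L^{-1}\|W\|_X^2-C_L\le\cE\le C_L(1+\|W\|_X^2),\label{equiv}\\
\ddt\Bigl(\cE+\tfrac\eps2\gamma^2\Bigr)+\nu\gamma^2
\le5\gamma\,\cP(\dot U,W)+C_L(1+\|W\|_X^2).\label{second}
\end{gather}
In the second case \eqref{weaklin} holds with $\|R\|_{X'}\le C_L(1+\|W\|_X)$.
\end{lemma}

\begin{proof}
Differentiating \eqref{eq} twice, we obtain \eqref{lin} with
\[
F=\ddot f-2\dot\cB(\dot U,\cdot)-(\dot c\,a_s'+c^2a_s'')(v,\cdot).
\]
This function satisfies $\|F\|_{X'}\le C_L$ and
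\[
\dot F=-2\gamma\,\cP(\dot U,\cdot)-\gamma\,a_s'(v,\cdot)+O(1+\|W\|_X).
\]
In the second case \eqref{lin} holds in the sense of distributions, which gives
\eqref{weaklin} with $R=F-\cB(W,\cdot)$.

In the first case \eqref{cancel} applies directly. In the second case it holds
with $\cP(U,\dot W):=\ddt\cP(U,W)-\cP(\dot U,W)$. To see this, note that
$\cP(U,W)\in H^1$ by \eqref{dG} and \eqref{visc}, and that $F\in H^1(X')$.
Mollify \eqref{lin} in time. Since $\cB$ and $U$ are Lipschitz in $t$,
Friedrichs' lemma shows that the commutators of the mollifier with $\cB$ and
with $\cP(U,\cdot)$ tend to zero in $H^1_{\rm loc}$. We include them in $F$,
apply Lemma~\ref{lem:cancel}, and pass to the limit. The same commutator
estimate gives the convergence of the term $\gamma\,\cP(U,\dot W)$.

Differentiation of \eqref{dG} and of the law for the tip gives
\begin{align*}
\ddot G&=\cP(U,\dot W)+3\cP(\dot U,W)-a_s'(v,w)-\mathfrak m,\\
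\gamma\ddot G&=\tfrac\eps2\ddt\gamma^2+(\p_c\kappa+\nu)\gamma^2+\gamma\mathfrak n,
\end{align*}
where
\begin{align*}
\mathfrak m&=a_s'(\dot v,\dot v)+2c\,a_s''(v,\dot v)+\tfrac12\dot c\,a_s''(v,v)
+\tfrac12c^2a_s'''(v,v),\\
\mathfrak n&=c^2\p_s^2\kappa+2c\dot c\,\p_s\p_c\kappa+\dot c^2\p_c^2\kappa
+\dot c\,\p_s\kappa .
\end{align*}
We insert these formulas and the one for $\dot F$ into \eqref{cancel}. The
terms $\gamma\,a_s'(v,w)$ cancel, and we get
\[
\ddt\Bigl(\tfrac12\cB(W,W)-\langle F,W\rangle+\tfrac\eps2\gamma^2\Bigr)
+(\p_c\kappa+\nu)\gamma^2+\gamma(\mathfrak m+\mathfrak n)
=5\gamma\,\cP(\dot U,W)+O(1+\|W\|_X^2).
\]
The sum $\mathfrak m+\mathfrak n$ is a polynomial in $\dot c$ whose coefficients
depend smoothly on $(s,c,v,\dot v)$. Let $\mathfrak M$ be its primitive with
respect to $\dot c$ that vanishes at $\dot c=0$. Then $|\mathfrak M|\le C_L$ and
$\gamma(\mathfrak m+\mathfrak n)=\dot{\mathfrak M}+O(1+\|W\|_X)$. Hence
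\eqref{second} holds for
\[
\cE=\tfrac12\cB(W,W)-\langle F,W\rangle+\mathfrak M .
\]
Finally, $\|w\|=\|\dot p+cD\dot v+\dot cDv\|\le C_L$, so \eqref{equiv} follows
from \eqref{garding}.
\end{proof}

Fix a compact interval $I\subset(0,c_*)$ with $c_0$ in its interior. Values of
$(U,\dot U,\ddot U,s,c,\dot c)$ at a time $t_0\in[0,1]$ are called
\emph{admissible of size $M$} if they satisfy \eqref{eq}, \eqref{visc} and the
time derivatives of these equations at $t_0$, and if
\[
|s|\le s_*/2,\qquad c\in I,\qquad
\max\bigl(\|U\|_X,\|\dot U\|_X,\|\ddot U\|_X,|\dot c|\bigr)\le M .
\]

\begin{prop}\label{prop:visc}
For every $M$ there is $M'\ge M$, independent of $\nu$, and for every $\nu$
there is $\tau>0$, with the following property. For all admissible values of
size $M$ at $t_0$, the system \eqref{eq}, \eqref{visc} has a solution on
$[t_0,t_0+\tau]$ with the given $(U,\dot U,s,c,\dot c)$ at $t_0$, such that
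\[
U\in W^{2,\infty}(X),\qquad c\in H^2,\qquad\|\ddot U\|_X\le M',\qquad
|\dot c-\dot c(t_0)|\le\tfrac12 .
\]
\end{prop}

\begin{proof}
Denote the given values of $U,\dot U,\ddot U$ by
$\bar U_j=(\bar v_j,\bar p_j)$, $j=0,1,2$. We solve \eqref{gal2} with
$\bar v_0,\bar v_1,\bar v_2\in V_n$ and with the given values of
$(v,\dot v,s,c)$. The mass matrix is invertible and the given values satisfy
\eqref{gal2} at $t_0$. Hence the approximate solution attains the given values
of $\ddot v$ and $\dot c$, and $\dot U(t_0)=\bar U_1$. The differentiated
equations at $t_0$ give
\[
(\ddot p-\bar p_2,\varphi)=0\quad\text{for }\varphi\in V_n,\qquad
(\ddot p-\bar p_2,D\bar v_0)=\eps\gamma .
\]
Since $\ddot p+2\dot cD\bar v_1+cD\bar v_2=\p_t^3v-\gamma D\bar v_0$ at $t_0$,
we conclude as in Step 1 of Proposition~\ref{prop:apriori} that
$\|\ddot U(t_0)\|_X^2+\eps\gamma(t_0)^2\le C(M)$.

Suppose that $\|\ddot U\|_X\le M'$ and $|\dot c-\dot c(t_0)|\le\frac12$ on
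$[t_0,t]$, where $t-t_0\le\tau$. If $\tau$ is small in terms of $M$ and $M'$,
then Lemma~\ref{lem:second} applies with $L=3M+3$. By Young's inequality,
\[
\|\ddot U(t)\|_X^2+\nu\int_{t_0}^t\gamma^2\le C(M)+C(M,M',\nu)\,\tau .
\]
We choose $M'\ge M$ with $M'^2>C(M)+1$, and then $\tau$ small. Both assumed
bounds then hold strictly, so they persist on $[t_0,t_0+\tau]$.
Proposition~\ref{prop:compact} allows us to let $n\to\infty$. The initial values
are preserved, because $\dot U^n$ and $\dot c^n$ are equicontinuous.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}\label{sec:final}
\textit{Step 1: Bounds independent of $\nu$.} Let the data be admissible of
size $M_0$ at $t=0$. Let $M_0'$ be the corresponding constant from
Proposition~\ref{prop:visc}, and let $L=3M_0+3$. Fix $M\ge L$ with
\[
M^2\ge C_L\bigl(C_L(1+M_0'^2)+C_L+1\bigr),
\]
and let $M'$ correspond to $M$. Consider a solution of \eqref{eq} and
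\eqref{visc} on $[0,t_1]$ with the given initial data, $U\in W^{2,\infty}(X)$
and $c\in H^2$. Assume that $\|\ddot U\|_X\le M_0'$ near $t=0$, and that
\begin{equation}\label{boot1}
\|\ddot U\|_X\le M',\qquad|\dot c-c_1|\le1\qquad\text{on }[0,t_1].
\end{equation}
We claim that there is $T\in(0,1]$, independent of $\nu$, such that $t_1\le T$
implies
\begin{equation}\label{boot2}
\|\ddot U\|_X\le M,\qquad|\dot c-c_1|\le\tfrac12\qquad\text{on }[0,t_1].
\end{equation}

For small $T$, \eqref{boot1} and \eqref{visc} give
\[
\|U\|_X+\|\dot U\|_X+|\dot c|\le L,\qquad|s|\le s_*/2,\qquad c\in I,\qquad
G\ge\tfrac12\kappa(0,c_0).
\]
Thus the solution is $M''$-regular with $M''$ independent of $\nu$. We apply
Proposition~\ref{prop:normal} to $W=\ddot U$ and $\gamma=\ddot c$. Here
$e\le C(M')$ by Lemma~\ref{lem:second}. Integration of \eqref{nf1}, and of
\eqref{second} combined with \eqref{nf2}, yields
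\begin{align*}
|\dot c(t)-c_1|&\le2\eta M'+C(\eta,M')\,T,\\
C_L^{-1}\|\ddot U(t)\|_X^2-C_L&\le C_L(1+M_0'^2)+10\eta M'^2+C(\eta,M')\,T .
\end{align*}
Choosing first $\eta$ and then $T$ small, we obtain \eqref{boot2}.

\step{Step 2: Existence.} Fix $\nu$. Proposition~\ref{prop:visc} provides a
solution on a short interval with the properties assumed in Step 1. Suppose
that we have such a solution on $[0,t_1]$ with $t_1<T$. By \eqref{boot2} its
values at almost every time $t_0$ are admissible of size $M$. We choose such a
$t_0>t_1-\tau/2$ and continue from $t_0$ by Proposition~\ref{prop:visc}. The
functions $\dot U$ and $\dot c$ are continuous at $t_0$. Hence the extended
solution has the required regularity and satisfies \eqref{boot1} on
$[0,\min(t_0+\tau,T)]$. Since $\tau$ depends only on $M$ and $\nu$, we reach
the time $T$ in finitely many steps.

Now let $\nu\to0$. By \eqref{boot2} and Proposition~\ref{prop:compact} with
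$V_n=V$, a subsequence converges to a solution of \eqref{eq} with
$U\in W^{2,\infty}(0,T;X)$, $s\in W^{2,\infty}(0,T)$, $c\in I$ and
$G=\kappa(s,c)$. It has the initial value $U_0$ and satisfies
\eqref{griffith}.

\step{Step 3: Uniqueness and stability.} The solution just constructed is
$M''$-regular. Let $(\tilde U,\tilde s)$ be any solution, and use the notation
of Proposition~\ref{prop:diff}. By \eqref{diffeq}, equation \eqref{weaklin}
holds with
\[
\langle R,Z\rangle=-\cB_{s,\tilde c}(W,Z)-\ja{a}(\tilde v,\varphi),\qquad
\|R\|_{X'}\le C\mathfrak d .
\]
Proposition~\ref{prop:normal} therefore gives
\begin{gather*}
|\sigma(t)|\le\eta\bigl(\mathfrak d(t)+\mathfrak d(0)\bigr)
+C_\eta\int_0^t\mathfrak d,\\
\Bigl|\int_0^t\gamma\,\cP(\dot U,W)\Bigr|
\le\eta\bigl(\mathfrak d(t)^2+\mathfrak d(0)^2\bigr)+C_\eta\int_0^t\mathfrak d^2 .
\end{gather*}
We insert these bounds into \eqref{diff} and choose $\eta$ small. Gronwall's
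inequality yields \eqref{stab}, and in particular uniqueness.\qed

\begin{remark}[Compatible data]\label{rem:data}\upshape
We show that $\cZ_2$ contains data with any speed $c_0=c\in(0,c_*)$, for every
path and every toughness. For simplicity let $f=0$, let the material be
isotropic at $x_0$, and take $c_1=0$. Let $\mathcal Y$ be the space of all
$(v_0,v_1)\in V\times V$ for which
\[
h_0:=a_{0,c}(v_0,\cdot)\quad\text{and}\quad
h_1:=a_{0,c}(v_1,\cdot)+c\,a_0'(v_0,\cdot)
\]
belong to $H$, with the graph norm. By \eqref{elliptic}, such a pair yields
data that satisfy \eqref{eq} and its derivative at $t=0$ if
$v_2:=2cDv_1-h_0\in V$. These pairs are dense in $\mathcal Y$. Indeed, by
\eqref{garding} and the Lax--Milgram lemma, the map
\[
(v_0,v_1)\mapsto(h_0-2cDv_1+K_0v_0,\ h_1+Kv_1)
\]
is an isomorphism from $\mathcal Y$ to $H\times H$ for large $K_0$, and the
pairs in question form the preimage of $V\times H$.

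The initial values of $G$ and $\dot G$ are the continuous quadratic forms
\begin{align*}
G_0&=-(h_0,Dv_0)-\tfrac12a_0'(v_0,v_0),\\
G_1&=-(h_1,Dv_0)-(h_0,Dv_1)-a_0'(v_0,v_1)-\tfrac c2a_0''(v_0,v_0)
\end{align*}
on $\mathcal Y$. For $c<c_R$ the problem with frozen coefficients has a
solution that is homogeneous of degree $1/2$ and has a positive $J$-integral
\cite[Chapters 4 and 5]{Freund}. We cut it off and correct its traction on the
faces, which is of order $r^{1/2}$, by a function in $H^2(\Omega^\pm)$ that
vanishes on $\Gamma$. This gives $z\in V$ with $a_{0,c}(z,\cdot)\in H$, and
$G_0(z)>0$ by Lemma~\ref{lem:J}. By \eqref{garding} there is $z_1$ with
$(z,z_1)\in\mathcal Y$. On the plane $\xi_1(z,z_1)+\xi_2(0,z)$ we have
\[
G_0=\xi_1^2G_0(z),\qquad G_1=\xi_1^2G_1(z,z_1)+2\xi_1\xi_2G_0(z).
\]
Hence the equations $G_0=\kappa(0,c)$ and $G_1=c\,\p_s\kappa(0,c)$ have a
nondegenerate solution $(\xi_1,\xi_2)$. By the implicit function theorem it
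persists when the two spanning vectors are replaced by nearby vectors from the
dense subspace.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ADL} H.~Abels, G.~Dolzmann, Y.~Liu, Well-posedness of a fully coupled
Navier--Stokes/Q-tensor system with inhomogeneous boundary data,
\emph{SIAM J. Math. Anal.} 46 (2014), 3050--3077.

\bibitem{Caponi} M.~Caponi, Linear hyperbolic systems in domains with growing
cracks, \emph{Milan J. Math.} 85 (2017).

\bibitem{CLT} M.~Caponi, I.~Lucardesi, E.~Tasso, Energy-dissipation balance of
a smooth moving crack, \emph{J. Math. Anal. Appl.} 483 (2020).

\bibitem{CD} M.~Costabel, M.~Dauge, Crack singularities for general elliptic
systems, \emph{Math. Nachr.} 235 (2002).

\bibitem{DH} C.~M.~Dafermos, W.~J.~Hrusa, Energy methods for quasilinear
hyperbolic initial-boundary value problems. Applications to elastodynamics,
\emph{Arch. Rational Mech. Anal.} 87 (1985).

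\bibitem{DL} G.~Dal Maso, C.~J.~Larsen, Existence for wave equations on domains
with arbitrary growing cracks, \emph{Rend. Lincei Mat. Appl.} 22 (2011).

\bibitem{DLT1} G.~Dal Maso, C.~J.~Larsen, R.~Toader, Existence for constrained
dynamic Griffith fracture with a weak maximal dissipation condition,
\emph{J. Mech. Phys. Solids} 95 (2016).

\bibitem{DLT2} G.~Dal Maso, C.~J.~Larsen, R.~Toader, Existence for
elastodynamic Griffith fracture with a weak maximal dissipation condition,
\emph{J. Math. Pures Appl.} 127 (2019).

\bibitem{DLN} G.~Dal Maso, G.~Lazzaroni, L.~Nardini, Existence and uniqueness
of dynamic evolutions for a peeling test in dimension one,
\emph{J. Differential Equations} 261 (2016).

\bibitem{DLu} G.~Dal Maso, I.~Lucardesi, The wave equation on domains with
cracks growing on a prescribed path: existence, uniqueness, and continuous
dependence on the data, \emph{Appl. Math. Res. Express} (2017).

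\bibitem{DD} P.~Destuynder, M.~Djaoua, Sur une interpr\'etation math\'ematique
de l'int\'egrale de Rice en th\'eorie de la rupture fragile,
\emph{Math. Methods Appl. Sci.} 3 (1981).

\bibitem{DW} R.~Duduchava, W.~L.~Wendland, The Wiener--Hopf method for systems
of pseudodifferential equations with an application to crack problems,
\emph{Integral Equations Operator Theory} 23 (1995).

\bibitem{Eshelby} J.~D.~Eshelby, The elastic field of a crack extending
non-uniformly under general anti-plane loading,
\emph{J. Mech. Phys. Solids} 17 (1969).

\bibitem{Freund} L.~B.~Freund, \emph{Dynamic Fracture Mechanics}, Cambridge
University Press, 1990.

\bibitem{FL} A.~Friedman, Y.~Liu, Propagation of cracks in elastic media,
\emph{Arch. Rational Mech. Anal.} 136 (1996).

\bibitem{Giaquinta} M.~Giaquinta, \emph{Multiple Integrals in the Calculus of
Variations and Nonlinear Elliptic Systems}, Princeton University Press, 1983.

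\bibitem{HITW} J.~K.~Hunter, M.~Ifrim, D.~Tataru, T.~K.~Wong, Long time
solutions for a Burgers--Hilbert equation via a modified energy method,
\emph{Proc. Amer. Math. Soc.} 143 (2015).

\bibitem{Kostrov} B.~V.~Kostrov, On the crack propagation with variable
velocity, \emph{Int. J. Fracture} 11 (1975).

\bibitem{NS} S.~Nicaise, A.-M.~S\"andig, Dynamic crack propagation in a 2D
elastic body: the out-of-plane case, \emph{J. Math. Anal. Appl.} 329 (2007).

\end{thebibliography}

\end{document}
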